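# Almost Pure Nash Equilibria in Anonymous Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every anonymous game with $k$ strategies has a well-supported $\epsilon$-Nash equilibrium in which all but $\mathrm{poly}(k/\epsilon)$ players use pure strategies. The bound does not depend on the number $n$ of players, and the payoffs are arbitrary. Such an equilibrium can be computed in time $2^{\mathrm{poly}(k/\epsilon)}N$, which is linear in the size $N$ of the game.

We also prove that, once $n\ge Ck\ln n/\epsilon^3$, there is an $\epsilon$-approximate equilibrium in which each player picks one pure strategy and trembles uniformly. It can be found in time $N\cdot\mathrm{poly}(n)$. This gives a polynomial-time approximation scheme for anonymous games with as many as $o(n/\log n)$ strategies. For small constant $\epsilon$, the resulting threshold of order $k\log k$ players is optimal for equilibria of this form.

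Both results follow from new rounding theorems for sums of independent random unit vectors.

## 1 Introduction

Computing a Nash equilibrium is PPAD-complete [DGP, CDT], so it is important to find large classes of games in which equilibria can be approximated efficiently. *Anonymous games* are a central example. A player's payoff depends on her own strategy and on how many other players choose each strategy. With $n$ players and $k$ strategies the payoff tables have $N=nk\binom{n+k-2}{k-1}$ entries, which is $\Theta(n^k)$ for fixed $k$.

Daskalakis and Papadimitriou [DP08], extending their two-strategy result [DP07], gave a polynomial-time approximation scheme (PTAS) for every fixed $k$. They round an exact equilibrium to a grid while nearly preserving the distribution of the strategy counts. The exponent of $n$ in their running time is exponential in $k$, and they asked for a substantially better algorithm. Sharper covers of the same distributions later brought this exponent down to $O(k^2)$ [DDKT] and $O(k^3)$ [DKS], with a further factor that is quasi-polynomial in $1/\epsilon$ and doubly exponential in $k$. None of these bounds is polynomial in $N$ when $k$ is unbounded.

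We show that the distribution of an exact equilibrium need not be approximated at all, because much simpler equilibria always exist. *Every anonymous game has a well-supported $\epsilon$-Nash equilibrium in which only $\mathrm{poly}(k/\epsilon)$ players randomize* (Theorem 2.2). Searching for it takes time $2^{\mathrm{poly}(k/\epsilon)}N$, so the exponent of $N$ is one for every $k$ and $\epsilon$.

Pure approximate equilibria were known to exist when the payoffs have a small Lipschitz constant [DP07, AS], and they can fail to exist otherwise. For arbitrary payoffs and $k=2$, Daskalakis [D] found an equilibrium in which either $O(1/\epsilon^3)$ players randomize or all randomizing players use the same mixed strategy. He suggested that a similar structure theorem should hold for more strategies. Our theorem holds for all $k$ and has no second alternative. As far as we know, a bound independent of $n$ is new even for $k=2$.

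Our second result concerns games with many strategies, under the weaker notion of approximate equilibrium. Goldberg and Turchetta [GT] considered profiles in which everyone plays a pure strategy perturbed by a small uniform tremble. Cheng, Diakonikolas and Stewart [CDS] showed that such profiles achieve error $\tilde O(k^{11/3}n^{-1/3})$. Peretz, Schreiber and Schulte-Geers [PSS] improved this to $O(kn^{-1/3})$. These arguments use the Lipschitz constant of the perturbed game and say nothing once $k\ge n^{1/3}$. We obtain error
$$O\big((k\log n/n)^{1/3}\big)$$
in time $N\cdot\mathrm{poly}(n)$ (Theorem 2.4). Thus *anonymous games have a PTAS whenever $k=o(n/\log n)$*.

Some limitations are unavoidable. Two-player anonymous games are arbitrary bimatrix games, so under the Exponential Time Hypothesis for PPAD there is no PTAS for all pairs $(n,k)$ [R]. Under the same hypothesis there is no fully polynomial scheme even for $k=3$ [L]. At exponentially small error the problem is PPAD-complete [CDO, L]. Other limitations belong to our proofs. The polynomial in Theorem 2.2 has large degree, and for fixed $k$ our dependence on $\epsilon$ is worse than that of [DDKT, DKS].

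Section 2 states the two rounding theorems and derives the results on games. Sections 3 and 4 prove the rounding theorems. Section 5 gives extensions and lower bounds, and Section 6 lists open problems.

### 1.1 Definitions and Notation

Let $n,k\ge2$. Write $\Pi_m$ for the set of vectors in $\mathbb N^k$ with coordinate sum $m$, and $e_a$ for the unit vectors. An anonymous game gives each player $i\in[n]$ and strategy $a\in[k]$ a payoff function $u^i_a:\Pi_{n-1}\to[0,1]$.

A *profile* $p=(p_i)$ assigns to each player a distribution on $[k]$. Let the $X_i$ be independent, with $X_i=e_a$ with probability $p_i(a)$. Put
$$S(p)=\sum_iX_i,\qquad S_{-i}(p)=\sum_{j\ne i}X_j,\qquad v_{ia}(p)=\mathbb E\,u^i_a(S_{-i}(p)).$$
The *regret* of strategy $a$ for player $i$ is $\max_bv_{ib}(p)-v_{ia}(p)$. Following [DP08], $p$ is an *$\epsilon$-Nash equilibrium* if every strategy played with positive probability has regret at most $\epsilon$. This is the well-supported notion. It is an *$\epsilon$-approximate Nash equilibrium* if each player's expected regret is at most $\epsilon$.

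We compare profiles by
$$d(p,p')=\max_i\|S_{-i}(p)-S_{-i}(p')\|_{TV},$$
where $\|\cdot\|_{TV}$ is total variation distance. Note that $\|v(p)-v(p')\|_\infty\le d(p,p')$.

For $s\in[k]^m$ and $\eta\in[0,1]$, the *trembling profile* $s^\eta$ is defined as follows. With probability $1-\eta$ player $i$ plays her *intention* $s_i$. Otherwise she plays a uniformly random strategy. The law of $S(s^\eta)$ depends only on the count vector $z(s)=\sum_ie_{s_i}$.

Running times count arithmetic operations. All numbers involved have polynomial bit length.

## 2 The Main Results

The first rounding theorem replaces an arbitrary profile by a set of nearly pure profiles. These may be far from the original, but they are all close to one another.

**Theorem 2.1.** *For every $k\ge2$ and $\epsilon\in(0,1)$ there is $\Lambda\le(k/\epsilon)^{O(1)}$ with the following property. For every $n$, one can assign to each profile $q$ a set $R(q)$ of profiles such that:*

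1. *the set $\{(q,p):p\in R(q)\}$ is closed;*
2. *some $p\in R(q)$ has $\operatorname{supp}p_i\subseteq\operatorname{supp}q_i$ for all $i$;*
3. *every $p\in R(q)$ has $\sum_i(1-\max_ap_i(a))\le\Lambda$;*
4. *$d(p,p')\le\epsilon$ for all $p,p'\in R(q)$.*

**Theorem 2.2.** *There is an absolute constant $C$ such that, for every $\epsilon\in(0,1)$, every anonymous game with $k$ strategies has an $\epsilon$-Nash equilibrium in which at most $(k/\epsilon)^C$ players randomize. One can be computed in time $2^{(k/\epsilon)^C}N$.*

**Proof.** For $v\in[0,1]^{nk}$ and $\tau>0$, define a profile $q^\tau(v)$ by
$$q^\tau_i(v)(a)\ \propto\ \max\{0,\ v_{ia}-\max_bv_{ib}+\tau\}. \tag{1}$$
It is continuous in $v$, and it uses only strategies within $\tau$ of the best according to $v$. Consider the correspondence
$$v\ \mapsto\ \operatorname{conv}\{v(p):p\in R(q^\epsilon(v))\}.$$
Its values are nonempty and convex. Its graph is closed, by Property 1 and Carathéodory's theorem. Kakutani's theorem therefore gives a fixed point $v$.

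Take $p\in R(q^\epsilon(v))$ as in Property 2. The vector $v$ is an average of vectors $v(p')$ with $p'\in R(q^\epsilon(v))$, so Property 4 gives $\|v(p)-v\|_\infty\le\epsilon$. Hence $p$ is a $3\epsilon$-Nash equilibrium.

By Property 3 and Lemma 3.4 below, there is a profile within distance $2\epsilon$ of $p$, with no larger supports, in which at most $T$ players randomize and all probabilities are multiples of $1/Z$. Here $T,Z\le(k/\epsilon)^{O(1)}$. This profile is a $7\epsilon$-Nash equilibrium.

To find such a profile we guess the multiset of strategies and then assign them to players, as in [DP08]. There are $2^{\mathrm{poly}(k/\epsilon)}$ multisets of at most $T$ grid strategies. For each, there are at most $|\Pi_n|\le k|\Pi_{n-1}|$ count vectors for the pure players.

Fix a guess. It contains at most $T+k$ distinct strategies. If player $i$ takes one of them, the law of $S_{-i}$ is determined and has at most $(T+1)^k$ atoms. So in time $2^{\mathrm{poly}(k/\epsilon)}$ per player we can list the strategies of the guess whose support has regret at most $7\epsilon$ for her. Group the players by their lists. Whether the multiset can be assigned to the players is then a maximum flow problem on $2^{O(T+k)}$ nodes.

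Every successful assignment is a $7\epsilon$-Nash equilibrium, and some guess succeeds. The total time is $2^{\mathrm{poly}(k/\epsilon)}n|\Pi_{n-1}|$. Rescaling $\epsilon$ finishes the proof. ∎

The second rounding theorem produces pure intentions. It depends on $k$ only through the expected number of tremblers per strategy.

**Theorem 2.3.** *There is an absolute constant $C_1$ with the following property. Let $k+1\le n/2$, $\eta\le1$ and $\lambda:=\eta n/k\ge8$. For $f:\Pi_{n-1}\to[0,1]$ and $s\in[k]^{n-1}$, write $\bar f(s)=\mathbb Ef(S(s^\eta))$.*

1. *If $s$ and $s'$ differ in one position, then $|\bar f(s)-\bar f(s')|\le C_1/\sqrt\lambda$.*
2. *There is a continuous map from profiles $q$ of $n-1$ players to distributions $\Gamma_q$ on $\prod_i\operatorname{supp}q_i$ such that, for any functions $f_1,\dots,f_M:\Pi_{n-1}\to[0,1]$, some $s$ in the support of $\Gamma_q$ satisfies*
$$|\bar f_j(s)-\mathbb E_{\Gamma_q}\bar f_j|\le C_1\sqrt{\ln(2M)/\lambda}\qquad\text{for all }j.$$

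**Theorem 2.4.** *There is an absolute constant $C$ such that, if $\epsilon\in(0,1)$ and $n\ge Ck\ln n/\epsilon^3$, every anonymous game has an $\epsilon$-approximate Nash equilibrium of the form $s^{\epsilon/2}$. One can be computed deterministically in time $N\cdot\mathrm{poly}(n)$.*

**Proof.** Put $\eta=\epsilon/2$. For large $C$ the hypotheses of Theorem 2.3 hold, and $\lambda\ge C\ln n/(2\epsilon^2)$. For $s\in[k]^{n-1}$ let $F(s)=(\bar u^i_a(s))_{i,a}\in[0,1]^{nk}$.

Given $v$, let $q$ consist of the first $n-1$ strategies of $q^{\epsilon/4}(v)$. The map $v\mapsto\mathbb E_{\Gamma_q}F$ is continuous, so by Brouwer's theorem it has a fixed point $v$. Part 2 of Theorem 2.3 gives $s$ in the support of $\Gamma_q$ with
$$\|F(s)-v\|_\infty\le C_1\sqrt{\ln(2nk)/\lambda}.$$
Let player $n$ intend a strategy maximizing $v_{na}$.

The intentions of the opponents of a player $i<n$ are obtained from $s$ by replacing $s_i$ with $s_n$. By Part 1, all true expected payoffs are within $O(\sqrt{\ln n/\lambda})$ of $v$. For large $C$, every intention thus has regret at most $\epsilon/2$. Trembling adds at most $\epsilon/2$ to the expected regret.

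For the algorithm, we first tabulate $\bar f$ as a function of the count vector, for each $f=u^i_a$. Let $\beta_j=\binom{n-1}{j}(1-\eta)^j\eta^{n-1-j}$. For $w\in\Pi_j$ compute
$$f_{n-1}=f,\qquad f_j(w)=\frac1k\sum_af_{j+1}(w+e_a),$$
$$g_0=\beta_0f_0,\qquad g_j(w)=\beta_jf_j(w)+\sum_{a:\,w_a>0}\frac{w_a}{j}\,g_{j-1}(w-e_a).$$
Given that $j$ players do not tremble, they form a uniformly random $j$-subset. Hence $g_{n-1}(z(s))=\bar f(s)$.

Now go through all $z\in\Pi_n$. Allow player $i$ to intend $a$ if $z_a\ge1$ and $a$ has regret at most $\epsilon/2$ against trembling opponents with intention counts $z-e_a$. A maximum flow decides whether allowed intentions with count vector $z$ exist, and some $z$ succeeds. Since $k\le n$, the total time is $N\cdot\mathrm{poly}(n)$. ∎

### 2.1 Discussion of Proof Techniques

Neither result can be proved by approximating the counts of a given equilibrium. For example, a binomial distribution with many fair trials is far in total variation from every sum with few random terms. We therefore round first and take a fixed point afterwards.

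This requires the rounding to be continuous, and that is impossible player by player. A continuous self-map of the space of profiles that never enlarges supports sends every face into itself. It is therefore onto, and its image contains the fully mixed profile. The way out is to let the choices of individual players jump, provided that the distribution of the counts barely notices.

For Theorem 2.1 we measure how much the players mix between each pair of strategies, and we cap this quantity at a level $K$. Probability moves only between strategies that have reached the cap. The randomness that remains in those directions hides the arbitrary choices made by the rounding.

Theorem 2.3 needs a different argument, because the trembles are too weak to hide these choices in total variation. Changing every count by one is a displacement of length $\sqrt k$, against noise of size $\sqrt\lambda$ in each coordinate. Instead we draw the intentions from a distribution that strongly favors balanced counts. The count vector then has a strongly Rayleigh distribution on a unit cube, up to a small error. For such distributions we prove that each fixed payoff is concentrated, with no loss in the dimension.

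## 3 Proof of Theorem 2.1

### 3.1 Capping the Overlaps

For strategies $a\ne b$, define the *overlap*
$$c_{ab}(p)=\sum_ip_i(a)p_i(b).$$
The overlaps determine the covariance matrix $L(p)$ of $S(p)$:
$$x^{\top}L(p)x=\sum_{a<b}c_{ab}(p)(x_a-x_b)^2. \tag{2}$$

We use the size-free central limit theorem of [DDKT, Theorem 1] in the following form.

**Fact 3.1.** *There are absolute constants $C_0,c_0>0$ with the following property. Let $Y$ be a sum of any number of independent random unit vectors in at most $k$ dimensions, with one coordinate deleted. Suppose its covariance matrix has least eigenvalue at least $\kappa\ge1$. Then $Y$ is within total variation distance $C_0k^{C_0}\kappa^{-c_0}$ of the Gaussian with the same mean and covariance, rounded to the nearest integer point.*

Put $\epsilon_0=\epsilon/4$ and $D=k(k+1)$. Choose $H\ge4k^2$, which implies $H\ge 2D+2$, such that
$$k^2e^{-H/16}\le\epsilon_0,\qquad 2C_0k^{C_0+1}(H/4k^2)^{-c_0}\le\epsilon_0 .$$
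Put $W=8k^2H/\epsilon_0+2D+2$. Choose $K\ge H$ such that $\rho:=8k^3W/\sqrt K$ satisfies $\rho\sqrt k\le\epsilon_0$. All of $H,W,K$ can be taken to be $(k/\epsilon)^{O(1)}$.

Given $q$, join $a$ and $b$ by an edge when $c_{ab}(q)\ge K$. Call the connected components of this graph *cells*. Let $R(q)$ be the set of profiles $p$ such that:

* **(R1)** $p_i(A)=q_i(A)$ for every player $i$ and every cell $A$;
* **(R2)** $\|\sum_ip_i-\sum_iq_i\|_1\le D$;
* **(R3)** $|c_{ab}(p)-\min\{c_{ab}(q),K\}|\le D$ for all $a\ne b$.

For Property 1, note that (R2) and (R3) are closed conditions. Given a convergent sequence of pairs $(q,p)$, pass to a subsequence on which the graph is constant. The graph of the limit contains this graph, so its cells are unions of the earlier cells. Hence (R1) also passes to the limit.

Property 3 holds with $\Lambda=k^2(K+D)$, since
$$\sum_i\big(1-\max_ap_i(a)\big)\le\sum_i\Big(1-\sum_ap_i(a)^2\Big)=2\sum_{a<b}c_{ab}(p).$$

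### 3.2 The Merging Lottery

We prove Property 2. Each player starts with $p_i=q_i$ and goes through the pairs $\{a,b\}$ with $c_{ab}(q)>K$ in a fixed order. At such a pair she does nothing with probability $K/c_{ab}(q)$. Otherwise she *merges* it: she moves all her current mass on $\{a,b\}$ to $a$ or to $b$, with probabilities proportional to the two current masses. If both masses are zero, nothing changes. This is the basic step of pivotal sampling [DT].

A merge preserves the mass of each cell and never enlarges the support. It preserves the expectation of $p_i$ and makes $p_i(a)p_i(b)$ zero. For any other pair $\{a',b'\}$ it preserves the expectation of $p_i(a')p_i(b')$, because at most one factor changes. At the end, therefore,
$$\mathbb E\sum_ip_i=\sum_iq_i,\qquad \mathbb E\,c_{ab}(p)=\min\{c_{ab}(q),K\}. \tag{3}$$

Record a strategy $p_i$ by the vector of its $k$ probabilities and its $\binom k2$ pairwise products. This vector lies in $\mathbb R^{D/2}$. Let $Y_i$ be the finite set of records that player $i$ obtains with positive probability. By (3), the target vector lies in $\sum_i\operatorname{conv}Y_i$.

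By the Shapley–Folkman lemma [S], the target equals $\sum_iy_i$, where every $y_i\in\operatorname{conv}Y_i$ and $y_i\in Y_i$ for all but $D/2$ players. Give each exceptional player any outcome in her set $Y_i$. This changes $\sum_ip_i$ by at most $D$ in $\ell_1$, and each overlap by at most $D/2$. The resulting profile satisfies (R1)–(R3) and has no new support.

### 3.3 Conditioning on Blocks

It remains to prove Property 4. Fix $p,p'\in R(q)$ and a player $j$. Below, sums over $i$ omit $j$.

Call the connected components of the graph $\{ab:c_{ab}(q)\ge H\}$ *blocks*. Each block is a union of cells. By (R1), the strategies $p_i$, $p_i'$ and $q_i$ give it the same mass.

We sample both profiles in two stages. First, each player $i$ independently chooses a block $G_i$ according to $q_i$, and this choice is shared by the two profiles. Then she chooses a strategy from
$$r_i=p_i(\cdot\mid G_i)\qquad\text{or}\qquad r_i'=p_i'(\cdot\mid G_i),$$
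respectively. Writing $G=(G_i)$, we have
$$\|S_{-j}(p)-S_{-j}(p')\|_{TV}\le\mathbb E_G\|S(r)-S(r')\|_{TV}. \tag{4}$$
Observe that $r_i$ and $r_i'$ give the same mass to each cell.

**Lemma 3.2.** *With probability at least $1-2\epsilon_0$ over $G$, both of the following hold.*

*(a) $\|\sum_ir_i-\sum_ir_i'\|_1\le W$, and $|c_{ab}(r)-c_{ab}(r')|\le W$ for all $a\ne b$.*

*(b) Both $c_{ab}(r)$ and $c_{ab}(r')$ are at least $H/4$ when $c_{ab}(q)\ge H$, and at least $K/4$ when $c_{ab}(q)\ge K$.*

**Proof.** Let $\sigma_i$ be the probability that player $i$ does not choose her most likely block. Then $\sigma_i\le1-\sum_Bq_i(B)^2$, where $B$ runs over the blocks. Strategies in different blocks have overlap less than $H$ in $q$, so $\sum_i\sigma_i\le k^2H$.

If player $i$ chooses her most likely block, then $\|r_i-p_i\|_1=2\sigma_i$. Otherwise this distance is at most $2$. So $\mathbb E\|r_i-p_i\|_1\le4\sigma_i$, and the same holds for $r_i'$ and $p_i'$. By Markov's inequality, with probability at least $1-\epsilon_0$,
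$$\sum_i\big(\|r_i-p_i\|_1+\|r_i'-p_i'\|_1\big)\le8k^2H/\epsilon_0 .$$
Also $|r_i(a)r_i(b)-p_i(a)p_i(b)|\le\|r_i-p_i\|_1$. By (R2) and (R3), the means and the overlaps of $p$ and $p'$ differ by at most $2D$. Omitting player $j$ adds at most $2$. This proves (a).

For (b), let $a,b$ lie in a block $B$. Then $c_{ab}(r)$ is a sum of independent variables in $[0,1]$. Its mean is
$$\sum_{i:\,q_i(B)>0}\frac{p_i(a)p_i(b)}{q_i(B)}\ \ge\ c_{ab}(p)-1\ \ge\ \min\{c_{ab}(q),K\}-D-1 .$$
In the two cases of (b), this is at least $H/2$ and $K/2$, respectively. By the Chernoff bound, the sum falls below half of that value with probability at most $e^{-H/16}$. There are at most $k^2$ such events for $r$ and $r'$ together, so (b) fails with probability at most $\epsilon_0$. ∎

### 3.4 Comparing the Moments

Fix $G$ as in Lemma 3.2. Let $m,m'$ be the means of $S(r),S(r')$, and let $L,L'$ be their covariance matrices.

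The error $W$ is larger than $H$, so Lemma 3.2 alone does not make $L$ and $L'$ close. The point is that the two profiles differ only inside cells, where the variance is of order $K$.

**Lemma 3.3.** *For every $x\in\mathbb R^k$,*
$$|x^\top(m-m')|\le\rho\sqrt{x^\top Lx},\qquad |x^\top(L-L')x|\le\rho\,x^\top Lx .$$

**Proof.** Let $\alpha$ be the largest difference between two coordinates of $x$ in one cell. Let $\beta$ be the largest difference between two coordinates in one block. Apply (2), Lemma 3.2(b) and Cauchy–Schwarz along a path of fewer than $k$ edges. This gives
$$x^\top Lx\ge\frac{K}{4k}\alpha^2,\qquad x^\top Lx\ge\frac{H}{4k}\beta^2. \tag{5}$$

Choose a representative in each cell. Let $\bar x$ be constant on each cell and agree with $x$ at its representative. Since $r_i$ and $r_i'$ have the same cell masses,
$$\bar x^\top(m-m')=0,\qquad \bar x^\top(L-L')\bar x=0 .$$
As $\|x-\bar x\|_\infty\le\alpha$, we get
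$$|x^\top(m-m')|\le W\alpha\le W\sqrt{4k/K}\,\sqrt{x^\top Lx},$$
which proves the first claim. For the second,
$$x^\top(L-L')x=\sum_{a<b}\big(c_{ab}(r)-c_{ab}(r')\big)\big[(x_a-x_b)^2-(\bar x_a-\bar x_b)^2\big].$$
Only pairs inside a block contribute. For such a pair, the bracket has absolute value at most $(2\alpha)(2\beta)$. By (5), the absolute value of the sum is at most
$$2k^2W\alpha\beta\le\frac{8k^3W}{\sqrt{HK}}\,x^\top Lx\le\rho\,x^\top Lx .\qquad∎$$

Given $G$, the counts in different blocks are independent. The total in each block is fixed, and it is the same for $r$ and $r'$. So we lose nothing by deleting one coordinate from each block.

If $x$ vanishes on the deleted coordinates, then $\beta\ge\|x\|_\infty$. By (5), which holds for $L'$ as well, both reduced covariance matrices have least eigenvalue at least $H/4k^2$. Apply Fact 3.1 in every block with more than one strategy. By the choice of $H$, replacing both sums with rounded Gaussians costs at most $\epsilon_0$ in total.

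By Lemma 3.3, the means of the two Gaussians are at Mahalanobis distance at most $\rho$. The eigenvalues $t_l$ of one covariance matrix relative to the other lie in $[1-\rho,1+\rho]$, and $\rho\le1/2$. The relative entropy of the Gaussians is therefore at most
$$\tfrac12\Big(\rho^2+\sum_l(t_l-1-\ln t_l)\Big)\le k\rho^2 .$$
By Pinsker's inequality their distance is at most $\rho\sqrt k\le\epsilon_0$, and rounding cannot increase it.

Thus $\|S(r)-S(r')\|_{TV}\le2\epsilon_0$, except with probability $2\epsilon_0$. By (4), $d(p,p')\le4\epsilon_0=\epsilon$. This completes the proof of Theorem 2.1. ∎

### 3.5 Removing Small Probabilities

Property 3 still allows many players to randomize very slightly. A Poisson approximation, of the kind used in [DP07], removes them.

**Lemma 3.4.** *Let $\Lambda\ge1$, and suppose $\sum_i(1-\max_ap_i(a))\le\Lambda$. Put $T=\lceil6k^2\Lambda^2/\epsilon\rceil$ and $Z=\lceil kT/\epsilon\rceil$. There is a profile within distance $2\epsilon$ of $p$, with no larger supports, in which at most $T$ players randomize and all probabilities are multiples of $1/Z$.*

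**Proof.** Let $a_i$ be a most likely strategy of player $i$, called her *anchor*. Put $\delta=\epsilon/(6k^2\Lambda)$. Call an entry $(i,b)$ *small* if $b\ne a_i$ and $0<p_i(b)<\delta$.

For each ordered pair $(a,b)$, let $t_{ab}$ be the total mass of the small entries $(i,b)$ with $a_i=a$. Set $\lfloor t_{ab}/\delta\rfloor$ of these entries to $\delta$ and the others to zero. Compensate on the anchors, which is possible because $p_i(a_i)\ge1/k>k\delta$. Call the result $\tilde p$. Its total mass outside the anchors is at most $\Lambda$, so at most $\Lambda/\delta\le T$ players randomize.

View $X_i-e_{a_i}$ as a move away from the anchor. Let $\tau_i\le k\delta$ be the probability of a small move, and $\beta_i$ the probability of any other move. Making the two kinds of move independent changes the law of $X_i$ by at most $2\beta_i\tau_i$ in total variation. Next, let each small move $e_b-e_{a_i}$ occur an independent Poisson number of times with mean $p_i(b)$. This costs at most $\tau_i^2$. Over all players the cost is at most $2k\delta\Lambda$. The same bound holds for $\tilde p$, with the same entries treated as small.

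The two resulting models differ only in the total Poisson intensities of at most $k^2$ moves. Each intensity differs by at most $2\delta$, even after one player is removed. Hence
$$d(p,\tilde p)\le4k\delta\Lambda+2k^2\delta\le\epsilon .$$
Finally, round every non-anchor probability down to a multiple of $1/Z$, and give the remainder to the anchor. This costs at most $Tk/Z\le\epsilon$. ∎

## 4 Proof of Theorem 2.3

### 4.1 The Balanced Distribution

Put $\gamma=1/(2kn)$ and define
$$\Gamma_q(s)\ \propto\ \gamma^{\|z(s)\|_2^2}\prod_{i<n}q_i(s_i).$$
The normalizing constant is positive. So $\Gamma_q$ is continuous in $q$, and it is supported on $\prod_i\operatorname{supp}q_i$.

A polynomial is *stable* if it does not vanish when all its variables have positive imaginary part. Setting variables to real values preserves stability, unless the result is zero. A distribution on $\{0,1\}^k$ is *strongly Rayleigh* if its generating polynomial is stable. We use two facts.

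**Fact 4.1** (a special case of [BB, Theorem 1.1]). *Let $w_0,\dots,w_d\ge0$, and suppose that $\sum_j\binom djw_jt^j$ is nonzero and has only real zeros. In a stable polynomial of degree at most $d$ in $x_a$, multiply each monomial by $w_j$, where $j$ is its degree in $x_a$. The result is stable or zero.*

**Fact 4.2** [BBL]. *Strongly Rayleigh distributions remain so after conditioning on the values of some coordinates. They are also negatively associated. In particular, $\mathbb E\prod_a\phi_a(\xi_a)\le\prod_a\mathbb E\phi_a(\xi_a)$ for nonnegative functions $\phi_a$ that are all nondecreasing or all nonincreasing.*

Fact 4.1 applies when $w$ is the indicator of two consecutive indices. It also applies to $w_j=\gamma^{j^2}$. Indeed, the coefficients $h_j=\binom dj\gamma^{j^2}$ satisfy $h_j^2>4h_{j-1}h_{j+1}$, and this forces all zeros to be real [K].

**Lemma 4.3.** *For every $q$ there is $z_0\in\mathbb N^k$ such that, for $s\sim\Gamma_q$, the vector $\xi=z(s)-z_0$ lies in $\{0,1\}^k$ with probability at least $1-1/n$. Conditioned on this event, $\xi$ is strongly Rayleigh.*

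**Proof.** The polynomial $\prod_{i<n}\sum_aq_i(a)x_a$ is stable. Applying the weights $\gamma^{j^2}$ in every variable gives, up to scaling, the generating polynomial of $z(s)$. So that polynomial is stable too.

Fix $a$. Apply the weights in all variables except $x_a$, and set those variables to $1$. The result is a real-rooted polynomial in $x_a$ with nonnegative coefficients. By Newton's inequalities, its coefficients are log-concave and have no internal zeros. Multiplying the $j$th coefficient by $\gamma^{j^2}$ gives, up to scaling, the probability $P_j$ that $z_a(s)=j$. Therefore
$$P_{j-1}P_{j+1}\le\gamma^2P_j^2 .$$

One of the two neighbors of a mode thus has at most $\gamma$ times the probability of the mode. Beyond either neighbor, the probabilities fall by a factor of at least $\gamma^{-2}$ at each step. So two consecutive values carry all but $\gamma/(1-\gamma)\le2\gamma$ of the mass. Let $(z_0)_a$ be the smaller of them. A union bound over $a$ gives the first claim.

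Conditioning on the event applies, in each variable, the indicator of two consecutive indices. By Fact 4.1 this preserves stability, and so does division by the monomial $x^{z_0}$. ∎

### 4.2 From Trembles to Poisson Noise

Let $\mu=\lambda/8\ge1$. Let $P\in\mathbb N^k$ have independent Poisson coordinates with mean $\mu$. We write $|w|$ for the coordinate sum of $w$.

**Lemma 4.4.** *Let $z_0\in\mathbb N^k$ and $\ell=n-1-|z_0|$, with $0\le\ell\le k$. For every $f:\Pi_{n-1}\to[0,1]$ there is $h:\mathbb N^k\to[0,1]$ such that*
$$|\bar f(s)-\mathbb E\,h(\xi+P)|\le2e^{-\lambda k/24}$$
*whenever $z(s)=z_0+\xi$ with $\xi\in\Pi_\ell$.*

**Proof.** Call the players counted by $z_0$ the *base players*. There are at least $n/2$ of them. Regard a vector $w$ with $|w|\ge\ell$ as a collection of players, and define $h(w)$ as the expected result of the following experiment.

1. Let every player of $w$ tremble independently with probability $\eta$.
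2. Sample the set of base players who tremble, and let $J$ be its size. If $J<|w|-\ell$, return $0$.
3. Otherwise add the base players who do not tremble, and add $J-(|w|-\ell)$ further players with uniformly random strategies. Return $f$ of the resulting count vector.

For $|w|<\ell$ put $h(w)=0$.

Take $w=\xi+P$, so that $|w|-\ell=|P|$. Given $|P|$, the players of $P$ have independent uniform strategies, and they still do after trembling. Condition on $|P|$ and on the set of base tremblers, with $J\ge|P|$. The experiment then produces the trembled players of $\xi$, the base players who do not tremble, and $J$ uniform players. This is exactly the law of $S(s^\eta)$ given that set of base tremblers.

The error is therefore at most $\Pr[J<|P|]$. Here $\mathbb EJ\ge\lambda k/2$ and $\mathbb E|P|=\lambda k/8$. Chernoff bounds at the threshold $\lambda k/4$ finish the proof. ∎

### 4.3 Concentration

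Let $Q_0$ be the Poisson distribution with mean $\mu$, and let $Q_1$ be $Q_0$ shifted up by one. Since $Q_1(j)/Q_0(j)=j/\mu$,
$$\sum_j\frac{(Q_1(j)-Q_0(j))^2}{Q_0(j)}=\frac1\mu. \tag{6}$$

**Lemma 4.5.** *Let $\pi$ be strongly Rayleigh on $\{0,1\}^k$, let $h:\mathbb N^k\to[0,1]$, and put $g(\xi)=\mathbb E\,h(\xi+P)$. For every $t>0$,*
$$\pi\big(|g-\mathbb E_\pi g|\ge t\big)\le2e^{-\mu t^2}.$$

Concentration for functions of strongly Rayleigh variables that are Lipschitz in Hamming distance is due to Pemantle and Peres [PP]. Their bound would lose a factor of $k$ in the exponent here. Our proof combines a comparison with erasure channels, as in Polyanskiy and Wu [PW], with an entropic independence argument in the style of [AJKPV].

**Proof.** Let $\pi'$ be any distribution absolutely continuous with respect to $\pi$. For a random variable $V$ generated from $\xi$, write $\mathcal D(V)$ for the relative entropy of its law under $\pi'$ with respect to its law under $\pi$. We show that
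$$\mathcal D(\xi+P)\le\frac2\mu\,\mathcal D(\xi). \tag{7}$$

*Step 1: one coordinate.* Put $Q_\alpha=(1-\alpha)Q_0+\alpha Q_1$. We claim that
$$\mathrm{KL}(Q_\alpha\|Q_\beta)\le\mu^{-1}\,\mathrm{KL}\big(\mathrm{Ber}(\alpha)\|\mathrm{Ber}(\beta)\big).$$
This is trivial for $\beta\in\{0,1\}$. Otherwise both sides vanish, together with their derivatives in $\alpha$, at $\alpha=\beta$. By (6), the second derivative of the left side is
$$\sum_j\frac{(Q_1(j)-Q_0(j))^2}{Q_\alpha(j)}\le\frac1{\mu(1-\alpha)}\le\frac1{\mu\,\alpha(1-\alpha)} .$$
The last expression is the second derivative of the right side, so the claim follows.

*Step 2: comparison with erasures.* Suppose $V$ is generated from $\xi$ without using $P_a$. The chain rule and Step 1 give
$$\mathcal D(V,\xi_a+P_a)\le(1-\mu^{-1})\,\mathcal D(V)+\mu^{-1}\,\mathcal D(V,\xi_a).$$
Applying this to each coordinate in turn yields
$$\mathcal D(\xi+P)\le\mathbb E_I\,\mathcal D(\xi_I), \tag{8}$$
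where the random set $I$ contains each coordinate independently with probability $1/\mu$.

*Step 3: the marginals.* We claim that
$$\sum_a\mathcal D(\xi_a)\le2\,\mathcal D(\xi). \tag{9}$$
Let $\phi_a\ge0$ be the density of the $a$th marginal of $\pi'$ with respect to that of $\pi$. Then $\mathbb E_\pi\phi_a=1$, and $\phi_a$ is monotone because it is a function of one bit. Split the $\phi_a$ into nondecreasing and nonincreasing ones. Fact 4.2 and Cauchy–Schwarz give $\mathbb E_\pi\prod_a\phi_a^{1/2}\le1$. The variational inequality $\mathbb E_{\pi'}\psi\le\mathrm{KL}(\pi'\|\pi)+\ln\mathbb E_\pi e^\psi$, with $\psi=\frac12\sum_a\ln\phi_a$, now gives (9).

*Step 4: random sets of coordinates.* Let $\Delta_j$ be the average of $\mathcal D(\xi_I)$ over all sets $I$ of size $j$, so that $\Delta_0=0$ and $\Delta_k=\mathcal D(\xi)$. By Fact 4.2, (9) also applies after conditioning on $\xi_I$. With the chain rule this gives
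$$\Delta_{j+1}-\Delta_j\le\frac2{k-j}(\Delta_k-\Delta_j).$$
By induction on $j$,
$$\Delta_k-\Delta_j\ge\frac{(k-j)(k-j-1)}{k(k-1)}\,\Delta_k .$$
For $j=|I|$ as in (8), the fraction has expectation $(1-1/\mu)^2$. Hence $\mathbb E_I\mathcal D(\xi_I)\le(2/\mu)\Delta_k$, which proves (7).

Finally, suppose the event $E=\{g\ge\mathbb E_\pi g+t\}$ has positive probability, and let $\pi'$ be $\pi$ conditioned on $E$. Then $\mathcal D(\xi)=\ln(1/\pi(E))$. The two laws of $\xi+P$ are at total variation distance at least $t$. Pinsker's inequality and (7) give
$$2t^2\le\frac2\mu\ln\frac1{\pi(E)} .$$
So $\pi(E)\le e^{-\mu t^2}$. The lower tail follows by replacing $h$ with $1-h$. ∎

### 4.4 Completing the Proof

For Part 1, write $z(s)=z_0+e_a$ and $z(s')=z_0+e_b$. By (6) and Cauchy–Schwarz, $\|Q_0-Q_1\|_{TV}\le1/(2\sqrt\mu)$. So $e_a+P$ and $e_b+P$ are within distance $1/\sqrt\mu$. Lemma 4.4 gives
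$$|\bar f(s)-\bar f(s')|\le\mu^{-1/2}+4e^{-\lambda k/24}=O(\lambda^{-1/2}).$$

For Part 2, take $z_0$ from Lemma 4.3 and condition on $\xi\in\{0,1\}^k$. This changes each $\mathbb E\bar f_j$ by at most $1/n$. It also shows that $0\le n-1-|z_0|\le k$, so Lemma 4.4 applies to every $f_j$.

Apply Lemma 4.5 with $t=\sqrt{\ln(4M)/\mu}$, and take a union bound. With conditional probability at least $1/2$, all $j$ satisfy
$$|\bar f_j(s)-\mathbb E_{\Gamma_q}\bar f_j|\le t+4e^{-\lambda k/24}+1/n .$$
Since $\lambda\le n$, the right side is $O(\sqrt{\ln(2M)/\lambda})$. ∎

## 5 Extensions and Lower Bounds

Theorem 2.4 leaves only games with nearly as many strategies as players, or more. Exhaustive search handles these in time exponential in $\tilde O(k)$.

**Corollary 5.1.** *For all $n$ and $k$, an $\epsilon$-approximate Nash equilibrium of an anonymous game can be computed in time*
$$N\cdot\mathrm{poly}(n)+\exp\big(O(k\ln^3(k/\epsilon)/\epsilon^5)\big).$$

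**Proof.** If Theorem 2.4 does not apply, then $n=O(k\ln(k/\epsilon)/\epsilon^3)$. By [BBP], every $n$-player game with $k$ strategies has an $\epsilon$-approximate equilibrium in which each player is uniform on a multiset of $r=O(\ln(nk/\epsilon)/\epsilon^2)$ strategies. Test all $k^{rn}$ such profiles. ∎

The structure theorem also covers games with $t$ *types* of players, where payoffs depend on the counts within each type. Treat each pair of a type and a strategy as a separate strategy. Rescale the payoffs to $[1/2,1]$, and let strategies of the wrong type pay $0$. Theorem 2.2 then gives an $\epsilon$-Nash equilibrium with $\mathrm{poly}(tk/\epsilon)$ randomizing players.

The number of randomizing players must grow at least linearly with $k$. Let $\lfloor(k-1)/4\rfloor$ pairs of players each play matching pennies on four private strategies, with payoffs in $\{1/2,1\}$ there and $0$ elsewhere. Give all other players one further, dominant strategy. For $\epsilon<1/2$, both players of every pair randomize in every $\epsilon$-Nash equilibrium.

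For constant $\epsilon$, Theorem 2.4 applies when $n$ is at least a large constant times $k\log k$. This order cannot be improved.

**Proposition 5.2.** *For all large $k$ and $k\le n\le(k\log_2k)/20$, there is an anonymous game in which no trembling profile $s^\eta$, for any $\eta\in[0,1]$, is a $0.01$-approximate Nash equilibrium.*

**Proof.** Let $\ell=\lfloor\log_2k\rfloor-1$. Use $2\ell$ strategies as *signs* $(j,\pm1)$ for $j\in[\ell]$. Use $2^\ell$ other strategies as *guesses* $\sigma\in\{\pm1\}^\ell$. Given the opponents' choices, let $x_j$ be the number of them playing $(j,+1)$ minus the number playing $(j,-1)$. Let $y_j$ be the sum of $\sigma_j$ over the opponents who play a guess $\sigma$.

There are $\ell$ *hiders* and $n-\ell$ *seekers*.

* Hider $j$ receives $\frac12+\frac12\mathbf 1[\,hy_j\le0\,]$ for playing the sign $(j,h)$.
* A seeker receives $\frac12+\frac12\mathbf 1[\,\langle\sigma,x\rangle\ge\ell/2\,]$ for playing the guess $\sigma$.
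* All other choices pay $0$.

Suppose $s^\eta$ is a $0.01$-approximate equilibrium. Trembling costs a hider at least $\eta/4$, so $\eta\le0.04$. Every intention then has regret less than $0.02$. Thus the hiders intend a sign vector $h\in\{\pm1\}^\ell$, and the seekers intend guesses.

From a seeker's point of view, $\langle\sigma,x\rangle$ has mean $(1-\eta)\langle\sigma,h\rangle$. For large $k$ its variance is at most
$$\ell+2\ell\eta n/k\le\ell^2/160 .$$
By Chebyshev's inequality the guess $h$ pays at least $0.95$, while any guess with $\langle\sigma,h\rangle\le\ell/4$ pays at most $0.55$. So every seeker intends a guess with $\langle\sigma,h\rangle>\ell/4$.

Averaging over the coordinates, some hider $j$ sees $h_jy_j$ with mean at least $n/5$ and variance at most $n$. Her intention pays at most $0.55$, and the opposite sign pays at least $0.95$. This is a contradiction. ∎

## 6 Open Problems

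The smallest possible number of randomizing players in Theorem 2.2 lies between $\Omega(k)$ and $\mathrm{poly}(k/\epsilon)$. Is it $\tilde O(k)$ for constant $\epsilon$? Our proof loses large powers of $k$ because it controls total variation distance. The argument of Section 4 avoids this loss, but it needs trembles onto all strategies, which well-supported equilibria forbid.

Is there a PTAS when $k$ is proportional to $n$? Proposition 5.2 rules out trembling profiles in this range, but it is not a computational lower bound.

Finally, it would be interesting to bound the number of randomizing players when payoffs depend on a weighted sum of the players' actions, with a bound that grows only polylogarithmically in the weights.
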